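\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Hessian equations with random right-hand sides]
{Optimal rates and Gaussian fluctuations for Monge--Amp\`ere and
Hessian equations with random right-hand sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for the real and complex $k$-Hessian
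equations, including both Monge--Amp\`ere equations, in real dimension
$d\ge2$. The right-hand side is a bounded random field which
oscillates at scale $\eps$ and may vanish on large sets. The solutions
converge uniformly up to the boundary at the rate $\eps^{d/2}$ for
$d=2,3$ and $\eps^2\log^2(1/\eps)$ for $d\ge4$. The power of $\eps$ is
optimal in every dimension. The rescaled fluctuations converge to an
explicit Gaussian field for $d=2,3$, and in every dimension when the
right-hand side has a positive lower bound. A local energy estimate
and the Aleksandrov maximum principle show that the linearization
error is quadratic in a negative norm of the data, up to a logarithm.
Comparison with auxiliary Hessian equations and the Efron--Stein
inequality then give the limit law in high dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $2\le k\le n$, and let $\Omega\Subset\R^d$ be a smooth domain. In
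the real case, $d=n$ and $S(D^2u)$ is the $k$th elementary symmetric
function $\sigma_k$ of the eigenvalues of $D^2u$. In the complex case,
$d=2n$ and $S(D^2u)$ is $\sigma_k$ of the eigenvalues of
$(u_{i\bar j})$. We are concerned with the behavior as $\eps\to0$ of the
solutions to
\begin{equation}\label{eq:main}
 \begin{cases}
  S(D^2u_\eps)=f(x)\,\xi(x/\eps)&\text{in }\Omega,\\
  u_\eps=\varphi&\text{on }\partial\Omega,
 \end{cases}
\end{equation}
where $f,\varphi\in C^\infty(\bar\Omega)$, $f>0$ on $\bar\Omega$, and
$\xi$ is a random field of mean one. For $k=n$, these are the real and
complex Monge--Amp\`ere equations.

Let $\Gamma$ be the cone of real symmetric $d\times d$ matrices for
which $\sigma_1,\dots,\sigma_k$ of the relevant eigenvalues are
positive. A smooth function is admissible if its Hessian lies in
$\Gamma$. We assume that $\Omega$ has a defining function which is
admissible on $\bar\Omega$. This holds for uniformly convex domains
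and, in the complex case, for strongly pseudoconvex domains. For
bounded measurable $g\ge0$, let $u[g]$ denote the continuous weak
solution with density $g$ and boundary value $\varphi$; see
Subsection~\ref{sec:smooth}. Thus
\[
 g_\eps=f\,\xi(\cdot/\eps),\qquad u_\eps=u[g_\eps],\qquad
 u_0=u[f]\in C^\infty(\bar\Omega).
\]

Caffarelli--Souganidis--Wang \cite{CSW} proved homogenization of fully
nonlinear equations in stationary ergodic media.
Caffarelli--Souganidis \cite{CS} obtained the first rate of convergence,
and Armstrong--Smart \cite{AS} obtained an algebraic rate with a small
exponent. For linear equations in nondivergence form, Armstrong--Lin
\cite{AL} found the optimal bounds for the approximate correctors.
All these works assume uniform ellipticity, which fails for
\eqref{eq:main}.

For the real Monge--Amp\`ere equation, Caffarelli--Li \cite{CL} treated
periodic right-hand sides. Random data have mostly been studied in
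optimal matching, where Caracciolo--Lucibello--Parisi--Sicuro
\cite{CLPS} predicted that the equation may be replaced by its
linearization. Ambrosio--Stra--Trevisan \cite{AST} confirmed the
resulting asymptotics of the cost in dimension two.
Goldman--Huesmann--Otto \cite{GHO} proved quantitative linearization
estimates, and Goldman--Huesmann \cite{GH} deduced Gaussian
fluctuations of the displacement in dimensions two and three. These
arguments use optimal transport, which is not available for $k<n$ or
for the complex equations. On compact K\"ahler manifolds,
Li--Wang--Zheng \cite{LWZ} used cancellation in Green's formula to
estimate the effect of mollifying a H\"older density in the complex
Monge--Amp\`ere equation.

This leaves the problem of finding the exact exponent of convergence
for \eqref{eq:main} and the law of the fluctuations. To our knowledge,
neither has been determined for any $k\ge2$.

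We use the following model. Let $Q=[0,1)^d$, and let
$(\omega_z)_{z\in\Z^d}$ be independent identically distributed random
variables with values in a measurable space. For a fixed measurable
function $\Xi$, suppose that
\begin{equation}\label{eq:model}
 \begin{gathered}
 \xi(z+x)=\Xi\bigl(x,(\omega_{z+y})_{|y|_\infty\le1}\bigr)
 \qquad(x\in Q,\ z\in\Z^d),\\
 0\le\xi\le\Lambda,\qquad \E\,\xi(x)=1\quad\text{for a.e. }x.
 \end{gathered}
\end{equation}
Examples include random checkerboards and the normalized indicator
function of a union of unit balls centered at Poisson points. Set
\[
 \sigma^2=\sum_{z\in\Z^d}\Cov\Bigl(\int_Q\xi,\int_{z+Q}\xi\Bigr).
\]
Our first theorem gives the rate in the uniform norm.

\begin{theorem}\label{thm:rate}
Assume \eqref{eq:model}. For $1\le p<\infty$ and $0<\eps\le1/3$,
\begin{equation}\label{eq:rate}
 \bigl(\E\|u_\eps-u_0\|_{L^\infty(\Omega)}^p\bigr)^{1/p}\le C
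 \begin{cases}
  \eps^{d/2},&d=2,3,\\
  \eps^2\log^2(1/\eps),&d\ge4,
 \end{cases}
\end{equation}
where $C$ depends only on $p,n,k,\Lambda,\Omega,f,\varphi$. If
$\sigma^2>0$, then
\begin{equation}\label{eq:lower}
 \liminf_{\eps\to0}\eps^{-\min\{2,d/2\}}\,
 \E\|u_\eps-u_0\|_{L^1(\Omega)}>0.
\end{equation}
\end{theorem}

Let $L_0$ be the linearization of $u\mapsto S(D^2u)$ at $u_0$, and let
$L_0^{-1}$ be its inverse with zero boundary values. Denote by
$\mathcal G$ the centered Gaussian field with
\[
 \E\langle\mathcal G,\zeta\rangle^2
 =\sigma^2\int_\Omega f^2\,(L_0^{-1}\zeta)^2,
 \qquad\zeta\in C^\infty(\bar\Omega).
\]
In other words, $L_0\mathcal G$ is $\sigma f$ times white noise. The
second theorem identifies the fluctuations.

\begin{theorem}\label{thm:clt}
Assume \eqref{eq:model}.
\begin{enumerate}
\item If $d\le3$, then $\eps^{-d/2}(u_\eps-u_0)$ converges in law to
$\mathcal G$ in $C(\bar\Omega)$.
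\item If $d\ge2$ and $\xi\ge\lambda$ for a constant $\lambda>0$, then
\[
 \eps^{-d/2}\int_\Omega(u_\eps-\E u_\eps)\,\zeta
 \longrightarrow\langle\mathcal G,\zeta\rangle
\]
in law, jointly for any finite family of $\zeta\in C^\infty(\bar\Omega)$.
\item If $d\ge3$, then
$\bigl|\int_\Omega(\E u_\eps-u_0)\,\zeta\bigr|\le C_\zeta\,\eps^2$ for
every $\zeta\in C^\infty(\bar\Omega)$.
\end{enumerate}
\end{theorem}

We do not claim that the power of the logarithm in \eqref{eq:rate} is
sharp. The limit law for $d\ge4$ without a positive lower bound for
$\xi$ is not proved here, and the atomic data of the matching problem
are not covered.

The upper bound comes from a deterministic estimate, in which $g-f$
need not be small in any $L^p$ space.

\begin{theorem}\label{thm:det}
Let $g$ be measurable with $0\le g\le\Lambda_0$, and let
$v=L_0^{-1}(g-f)$. If $\eta>0$ and $\|Dv\|_{L^\infty(\Omega)}\le\eta$,
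then
\begin{equation}\label{eq:det}
 \|u[g]-u_0-v\|_{L^\infty(\Omega)}\le C\eta^2\log(2+1/\eta),
\end{equation}
where $C$ depends only on $n,k,\Lambda_0,\Omega,f,\varphi$.
\end{theorem}

The proofs must overcome two obstacles. One is the absence of a bound
for $D^2u_\eps$, so that the equation for $w=u_\eps-u_0$ has no upper
ellipticity bound. The other appears for $d\ge4$, where the error in
\eqref{eq:det} exceeds the size $\eps^{d/2}$ of the fluctuations.

For the uniform estimate, we integrate the nonlinear terms by parts
and bound them by the energy density of $w$. We localize this energy
at a single scale $r$ comparable to $\eta\log(1/\eta)$. The unbounded
coefficients are removed one Hessian factor at a time, in the manner
of the Chern--Levine--Nirenberg inequalities \cite{CLN}. This controls
the averages of $|w-v|$ on balls of radius $r$. To reach the supremum,
we compare $u_\eps$ with a local solution having the same oscillating
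density and apply the Aleksandrov estimate. As in B{\l}ocki's proof of
the uniform estimate \cite{BlockiABP}, the solution itself supplies
the localization. The three estimates hold up to the boundary, and a
continuity argument closes them.

For the limit law, we estimate the variance of the linearization error
by the Efron--Stein inequality. Del Barrio--Loubes \cite{dBL} used
this scheme for the empirical transport cost. Here it requires
homogenization of the equation linearized at $u_\eps$. We obtain this
from concavity and two auxiliary Hessian equations. Auxiliary
Monge--Amp\`ere equations were used by Guo--Phong--Sturm \cite{GPS} to
estimate Green's functions.

Section~\ref{sec:prelim} collects the properties of Hessian operators
and the auxiliary estimates. Theorem~\ref{thm:det} is proved in
Section~\ref{sec:uniform}. The probabilistic estimates occupy
Section~\ref{sec:fluct}, and Theorems~\ref{thm:rate} and~\ref{thm:clt}
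are deduced in Section~\ref{sec:proofs}.

\section{Hessian operators and auxiliary estimates}\label{sec:prelim}

In this section, we reduce the problem to smooth data, compare
solutions whose densities are close in a negative norm, and bound the
linearization error by the energy.

Write $M:N=\tr(MN)$, and let $|N|$ be the operator norm. The
polarization of the polynomial $S$ is denoted by $S(M_1,\dots,M_k)$,
and $M[j]$ stands for $j$ copies of $M$. Define symmetric matrices $T$
and $F$ by
\[
 T(M_1,\dots,M_{k-1}):N=S(M_1,\dots,M_{k-1},N),\qquad
 F(M)=kT(M[k-1]).
\]
The linearized operator at $u$ is $L_uh=F(D^2u):D^2h$, and
$L_0=L_{u_0}$.

The cone $\Gamma$ is open and convex, and it contains the positive
definite matrices. G{\aa}rding's inequality \cite{Garding} states that
\begin{equation}\label{eq:garding}
 S(M_1,\dots,M_k)\ge\prod_{i=1}^kS(M_i)^{1/k}
 \qquad(M_i\in\bar\Gamma).
\end{equation}
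In particular, $T(M_1,\dots,M_{k-1})\ge0$ for $M_i\in\bar\Gamma$. For
arbitrary smooth functions $h_i$,
\begin{equation}\label{eq:divfree}
 \text{the rows of }T(D^2h_1,\dots,D^2h_{k-1})\text{ have zero divergence}.
\end{equation}
In the real case, this is the polarized form of Reilly's identity
\cite{Reilly}. In the complex case, it says that
$dd^ch_1\wedge\dots\wedge dd^ch_{k-1}\wedge(dd^c|z|^2)^{n-k}$ is closed.

Fix $0<r_0\le1/2$ and a smooth admissible extension of $u_0$ to the
closed $r_0$-neighborhood of $\Omega$. On this neighborhood, set
$M_0=D^2u_0$ and $f=S(M_0)$. Choose $\kappa>0$ such that
$M_0-N\in\Gamma$ whenever $|N|\le2\kappa$. By \eqref{eq:garding},
\begin{equation}\label{eq:dominate}
 |S(M_1,\dots,M_{k-1},N)|\le\frac{|N|}{2\kappa}\,S(M_1,\dots,M_{k-1},M_0)
 \qquad(M_i\in\bar\Gamma).
\end{equation}
We may assume $\Lambda_0\ge\sup f$. Unless further dependence is
indicated, positive constants $c$ and $C$ depend only on
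$n,k,\Lambda_0,\Omega,f,\varphi$.

\subsection{The maximum principle and smooth approximation}\label{sec:smooth}

We use the following existence theorem. On a smooth bounded domain
$U$ with an admissible defining function, the Dirichlet problem with
smooth boundary values and a smooth positive density on $\bar U$ has a
unique admissible solution in $C^\infty(\bar U)$. This is due to
Caffarelli--Nirenberg--Spruck \cite{CNS} in the real case, and to
Caffarelli--Kohn--Nirenberg--Spruck \cite{CKNS} and Li \cite{Li} in the
complex case.

\begin{lemma}\label{lem:abp}
Let $u$ be smooth and admissible on the closure of a bounded open set
$U$, and put $g=S(D^2u)$. Then $F(D^2u)>0$. If
$W\in C^2(U)\cap C(\bar U)$ satisfies $W\le0$ on $\partial U$ and
$L_uW\ge-hg^{1-1/k}$ with $h\ge0$, then
\[
 \sup_UW\le C(n,k)\,\diam U\,\|h\|_{L^d(\{W>0\})}.
\]
\end{lemma}

\begin{proof}
For $N>0$, Maclaurin's inequality gives
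$S(N)^{1/k}\ge c(\det N)^{1/d}$. In the complex case, we also use that
averaging $N$ with its conjugate by the complex structure does not
decrease the determinant. By \eqref{eq:garding},
\[
 d\,\bigl(\det F(D^2u)\bigr)^{1/d}
 =\inf_{N>0,\ \det N=1}F(D^2u):N\ge cg^{1-1/k}.
\]
The Aleksandrov estimate \cite[Theorem~9.1]{GT}, applied on $\{W>0\}$,
bounds $\sup W$ by $C\diam U$ times the $L^d(\{W>0\})$ norm of
$hg^{1-1/k}(\det F(D^2u))^{-1/d}$.
\end{proof}

If $u$ and $u'$ are smooth and admissible with densities $g$ and $g'$,
then \eqref{eq:garding} gives
\begin{equation}\label{eq:concave}
 L_u(u'-u)\ge kg^{1-1/k}\bigl(g'^{1/k}-g^{1/k}\bigr).
\end{equation}
Hence, by Lemma~\ref{lem:abp},
\begin{equation}\label{eq:stability}
 \|u[g]-u[g']\|_{L^\infty(\Omega)}
 \le C\|g^{1/k}-g'^{1/k}\|_{L^d(\Omega)}.
\end{equation}
For measurable $0\le g\le\Lambda_0$, take smooth $0<g_j\le\Lambda_0$
with $g_j\to g$ in $L^1(\Omega)$. By \eqref{eq:stability}, the functions
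$u[g_j]$ have a uniform limit $u[g]$ which is independent of the
sequence. The weak continuity of Hessian measures and the comparison
principle \cite{BT,BlockiH,TW} identify it with the unique continuous
weak solution. The map $g\mapsto u[g]$ is continuous from $L^1$ to
$C(\bar\Omega)$ on this set of densities, so $u_\eps$ is a random
element of $C(\bar\Omega)$.

Put $v[g]=L_0^{-1}(g-f)$. By the $W^{2,p}$ estimates
\cite[Chapter~9]{GT}, $\|v[g]\|_{C^{1,1/2}(\bar\Omega)}\le C$ and
$v[g_j]\to v[g]$ in $C^1(\bar\Omega)$. It therefore suffices to prove
the deterministic estimates for smooth positive densities.

\subsection{Comparison in a negative norm}

The next lemma is Stampacchia's estimate \cite{Stampacchia}. We include
the proof to show that only a lower ellipticity bound enters.

\begin{lemma}\label{lem:stamp}
Let $V,V_0$ be smooth and admissible on the closure of a smooth bounded
domain $U$, with $V=V_0$ on $\partial U$ and $F(D^2V_0)\ge c_0I$.
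Suppose that
\[
 \Bigl|\int_U\bigl(S(D^2V)-S(D^2V_0)\bigr)\phi\Bigr|\le\eta\int_U|D\phi|
\]
for all Lipschitz $\phi$ vanishing on $\partial U$. Then
$|V-V_0|\le C(n,k,c_0)\,\eta\,|U|^{1/d}$.
\end{lemma}

\begin{proof}
Let $h=V-V_0$ and $A=\sum_{j=0}^{k-1}T(D^2V[j],D^2V_0[k-1-j])$. By
\eqref{eq:garding} and \eqref{eq:divfree},
\[
 \Div(ADh)=S(D^2V)-S(D^2V_0),\qquad A\ge(c_0/k)I.
\]
For $t\ge0$, testing with $(h-t)_+$ and using the Cauchy--Schwarz
inequality gives $\int_{\{h>t\}}|Dh|\le C\eta|\{h>t\}|$. By the Sobolev
inequality, $Y(t)=\int_U(h-t)_+$ satisfies
\[
 Y\le C\eta|\{h>t\}|^{1+1/d}=C\eta(-Y')^{1+1/d}.
\]
Thus $(Y^{1/(d+1)})'\le-c\eta^{-d/(d+1)}$ as long as $Y>0$. Since
$Y(0)\le C\eta|U|^{1+1/d}$, we obtain $h\le C\eta|U|^{1/d}$. The same
argument applies to $-h$.
\end{proof}

\subsection{The linearization error}\label{sec:error}

Let $g$ be smooth with $0<g\le\Lambda_0$ on $\bar\Omega$. Write
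$u=u[g]$, $w=u-u_0$, $v=v[g]$ and $M=D^2u$. Set
\[
 T_j=T(M[j],M_0[k-1-j]),\qquad s_j=S(M[j],M_0[k-j]),
\]
\[
 a=\sum_{j=0}^{k-1}T_j,\qquad e=aDw\cdot Dw,\qquad\Phi=F(M_0)Dv.
\]
Then $s_0=f$, $s_k=g$ and $a\ge T_0\ge cI$. Multilinearity and
\eqref{eq:dominate} give
\begin{equation}\label{eq:sj}
 T_j:D^2w=s_{j+1}-s_j,\qquad |T_j:N|\le C|N|s_j.
\end{equation}
Summing the first identity over $j$, we obtain
\begin{equation}\label{eq:w}
 \Div(aDw)=g-f=\Div\Phi,\qquad|\Phi|\le C|Dv|.
\end{equation}
Testing with $w$ yields
\begin{equation}\label{eq:global-energy}
 \int_\Omega e\le C\int_\Omega|w|,\qquad
 \int_\Omega e\le C\int_\Omega|Dv|^2.
\end{equation}

\begin{lemma}\label{lem:quadratic}
For every $\psi\in C^\infty(\bar\Omega)$ vanishing on $\partial\Omega$,
\begin{equation}\label{eq:quadratic}
 \Bigl|\int_\Omega(w-v)L_0\psi\Bigr|\le C\int_\Omega|D^2\psi|\,e.
\end{equation}
\end{lemma}

\begin{proof}
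For $0\le i\le k-2$, put $P_i(h)=T(D^2h,M[i],M_0[k-2-i])$. Since
$T_{i+1}-T_i=P_i(w)$, we have
\[
 L_0(v-w)=\sum_{j=0}^{k-1}(T_j-T_0):D^2w
 =\sum_{i=0}^{k-2}(k-1-i)\,P_i(w):D^2w.
\]
Both $w$ and $\psi$ vanish on $\partial\Omega$. By \eqref{eq:divfree}
and the symmetry of the polarization,
\[
 \int_\Omega\psi\,P_i(w):D^2w=\int_\Omega w\,P_i(w):D^2\psi
 =\int_\Omega w\,P_i(\psi):D^2w=-\int_\Omega P_i(\psi)Dw\cdot Dw.
\]
The matrix $Dw\otimes Dw$ belongs to $\bar\Gamma$. Hence
\eqref{eq:dominate} gives
\[
 |P_i(\psi)Dw\cdot Dw|\le C|D^2\psi|\,T_iDw\cdot Dw\le C|D^2\psi|\,e.
\]
Since $L_0$ is symmetric, \eqref{eq:quadratic} follows.
\end{proof}

The operator $L_0$ is uniformly elliptic and has smooth coefficients.
The kernel $G$ of $L_0^{-1}$ therefore satisfies the classical bounds
\cite{GW,Krasovskii}
\begin{equation}\label{eq:green}
 |D_xG(x,y)|\le C|x-y|^{1-d},\qquad
 |G(x,y)|\le C|x-y|^{2-d}\quad\text{if }d\ge3.
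\end{equation}
Extend $w$, $v$ and $e$ by zero outside $\Omega$. Let $\varrho_s$ be a
standard mollifier supported in $B_s(0)$.

\begin{corollary}\label{cor:mollified}
For $0<s\le1$ and $x\in\R^d$,
\[
 |\varrho_s*(w-v)(x)|\le C\int_\Omega\frac{e(y)\,dy}{(s+|x-y|)^d}.
\]
\end{corollary}

\begin{proof}
We may assume that $B_s(x)$ meets $\Omega$. Let
$\psi=L_0^{-1}(\varrho_s(x-\cdot))$. By \eqref{eq:green},
$|D\psi(y)|\le C(s+|x-y|)^{1-d}$. Fix $y\in\Omega$ and put
$R=(s+|x-y|)/4$. Then the oscillation of $\psi$ on $B_R(y)\cap\bar\Omega$
is at most $CR^{2-d}$. On this set, $L_0\psi=0$ if $R\ge s$, and in
every case $|L_0\psi|+R|DL_0\psi|\le CR^{-d}$. The rescaled interior and
boundary Schauder estimates \cite[Sections~6.1--6.2]{GT} give
$|D^2\psi(y)|\le CR^{-d}$. Now apply Lemma~\ref{lem:quadratic}.
\end{proof}

\section{Uniform estimates for the linearization error}\label{sec:uniform}

In this section, we prove three estimates at one scale $r$ and combine
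them to obtain Theorem~\ref{thm:det}.

We keep the notation of Subsection~\ref{sec:error} and assume
$\|Dv\|_{L^\infty}\le\eta$. The extension of $v$ is then
$\eta$-Lipschitz on $\R^d$. Put
\[
 N=\|w-v\|_{L^\infty(\Omega)},\qquad
 E=\sup_{x\in\R^d}r^{-d}\int_{B_r(x)}e.
\]
The three lemmas below assume that
\begin{equation}\label{eq:small}
 0<r\le r_0,\qquad N+\eta r\le\delta_0r^2,
\end{equation}
where $0<\delta_0\le1$ is a small constant fixed in the proofs. In
particular, $\eta\le r\le1/2$.

For a ball $B=B_R(x_0)$, let $c_B=v(x_0)$ if $B\subset\Omega$, and let
$c_B=0$ otherwise. In both cases,
\begin{equation}\label{eq:cB}
 |v-c_B|\le2\eta R\quad\text{in }B,\qquad
 w-c_B=0\quad\text{on }B\cap\partial\Omega.
\end{equation}

\subsection{Local energy and integral estimates}

\begin{lemma}\label{lem:energy}
Under \eqref{eq:small}, we have $E\le C(\eta^2+N^2/r^2)$.
\end{lemma}

\begin{proof}
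Fix $x_0\in\R^d$, and write $U_i=\Omega\cap B_{ir}(x_0)$. Let
$B=B_{(k+1)r}(x_0)$, $h=w-c_B$ and $H=N+2(k+1)\eta r$. By \eqref{eq:cB},
$|h|\le H\le C\delta_0r^2$ in $U_{k+1}$. Choose cutoffs
$0\le\chi_i\le1$ which equal one on $B_{ir}(x_0)$, have compact support
in $B_{(i+1)r}(x_0)$, and satisfy $r|D\chi_i|+r^2|D^2\chi_i|\le C$.

We test \eqref{eq:w} with $\chi_1^2h$. Using Young's inequality,
$a\ge cI$ and $\eta r\le H$, we obtain
\begin{equation}\label{eq:caccioppoli}
 \int_{U_1}e\le Cr^{-2}\int_{U_2}h^2\tr a+Cr^{d-2}H^2.
\end{equation}
By \eqref{eq:sj}, $\tr a\le C(s_0+\dots+s_{k-1})$. For $2\le i\le k$ and
$0\le j\le k-2$, two integrations by parts give
\[
 \int_\Omega\chi_ih^2(s_{j+1}-s_j)
 =-2\int_\Omega\chi_ih\,T_jDw\cdot Dw
  +\frac13\int_\Omega h^3\,T_j:D^2\chi_i.
\]
There are no boundary terms because $h=0$ on $B\cap\partial\Omega$.
Since $T_j\le a$ and $\int_Be\le Cr^dE$, it follows from \eqref{eq:sj}
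that
\[
 \int_{U_i}h^2s_{j+1}
 \le(1+CHr^{-2})\int_{U_{i+1}}h^2s_j+Cr^dHE.
\]
After at most $k-1$ applications of this inequality, we reach $s_0=f$.
Consequently
\[
 \int_{U_2}h^2\tr a\le Cr^d(H^2+HE).
\]
Substituting into \eqref{eq:caccioppoli} and taking the supremum over
$x_0$, we get
\[
 E\le CH^2/r^2+C\delta_0E.
\]
The number $E$ is finite since $u$ is smooth. For small $\delta_0$, the
last term is absorbed.
\end{proof}

\begin{lemma}\label{lem:mean}
Under \eqref{eq:small}, for every $x_0\in\Omega$,
\[
 r^{-d}\int_{B_r(x_0)}|w-v|\le C(E+\eta^2)\log(1/\eta).
\]
\end{lemma}

\begin{proof}
Let $q=w-v$. Since $\eta\le r$ and $|Dw|^2\le Ce$,
\[
 r^{-d}\int_{B_r(x_0)}|q-\varrho_\eta*q|
 \le\eta r^{-d}\int_{B_{2r}(x_0)}|Dq|\le C\eta(\sqrt E+\eta).
\]
We average the estimate of Corollary~\ref{cor:mollified}, with
$s=\eta$, over $x\in B_r(x_0)$. This gives
\[
 r^{-d}\int_{B_r(x_0)}|\varrho_\eta*q|
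 \le C\log(2r/\eta)\,r^{-d}\int_{B_{2r}(x_0)}e
 +C\int_{\Omega\setminus B_{2r}(x_0)}\frac{e(y)\,dy}{|y-x_0|^d}.
\]
Each dyadic annulus contributes at most $CE$ to the last integral, and
at most $C\log(1/r)$ of these annuli meet $\Omega$. The right-hand side
is therefore bounded by $CE\log(1/\eta)$.
\end{proof}

\subsection{The supremum estimate}

The equation for $w$ has a right-hand side of order one. We remove it
by subtracting a local solution with the same density.

\begin{lemma}\label{lem:sup}
Under \eqref{eq:small},
\[
 N\le C\eta r+C\sup_{x_0\in\Omega}r^{-d}\int_{B_r(x_0)}|w-v|.
\]
\end{lemma}

\begin{proof}
Choose $x_0\in\Omega$ with $|w-v|(x_0)=N$, and let $B=B_r(x_0)$ and
$U=B\cap\Omega$. Extend $g$ smoothly across $\partial\Omega$, and join
it to $f$ by a cutoff in a thin exterior layer. This produces a smooth
positive function $\tilde g$ on $\bar B$ with $\tilde g=g$ in $U$ and
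$\|\tilde g-f\|_{L^d(B\setminus\Omega)}\le\eta$. If $\phi$ is Lipschitz
and vanishes outside $B$, then \eqref{eq:w} gives
\[
 \int_B(\tilde g-f)\phi=-\int_\Omega\Phi\cdot D\phi
 +\int_{\partial\Omega}\phi\,\Phi\cdot\nu
 +\int_{B\setminus\Omega}(\tilde g-f)\phi,
\]
where $\nu$ is the outward normal. By the trace and Sobolev inequalities
in $W^{1,1}$, the absolute value of this expression is at most
$C\eta\int_B|D\phi|$. Let $V$ be the admissible solution of
\[
 S(D^2V)=\tilde g\quad\text{in }B,\qquad V=u_0\quad\text{on }\partial B.
\]
Lemma~\ref{lem:stamp} shows that $|V-u_0|\le C_1\eta r$.

Set $h=w-c_B$, $H=N+2\eta r$ and $m=r^{-d}\int_U|h|$. Then
$|h|\le H\le2\delta_0r^2$ in $U$. Define
\[
 b_+=V-u_0+C_1\eta r+\kappa|x-x_0|^2,\qquad
 b_-=h+H+\kappa|x-x_0|^2.
\]
We have $0\le b_\pm-\kappa|x-x_0|^2\le CH$. Since
$M_0-2\kappa I\in\Gamma$,
\[
 L_Vb_+=kg-F(D^2V):(M_0-2\kappa I)\le kg\quad\text{in }U,
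\]
and in the same way $L_ub_-\le kg$. Now consider
\[
 W_\pm=\pm(u-V-c_B)-C_1\eta r-\frac H8-\frac H{\kappa r^2}\,b_\pm.
\]
The functions $u$ and $V$ have the same density in $U$. By
\eqref{eq:concave}, both $L_VW_+$ and $L_uW_-$ are bounded below by
$-CHr^{-2}g$. Moreover,
\[
 W_\pm\le\pm h-\frac H8-\frac{H|x-x_0|^2}{r^2}.
\]
Together with \eqref{eq:cB}, this shows that $W_\pm\le0$ on $\partial U$
and $\{W_\pm>0\}\subset\{|h|>H/8\}$. Using $g\le\Lambda_0$,
Lemma~\ref{lem:abp}, and the inequalities of Chebyshev and Young, we
obtain
\[
 W_\pm(x_0)\le CHr^{-1}\bigl|U\cap\{|h|>H/8\}\bigr|^{1/d}
 \le CH^{1-1/d}m^{1/d}\le\frac H8+Cm.
\]
On the other hand,
$W_\pm(x_0)\ge\pm h(x_0)-2C_1\eta r-H/8-C\delta_0H$. For small
$\delta_0$, we conclude that
\[
 |h(x_0)|\le\frac H2+C\eta r+Cm.
\]
The lemma follows because $|h-(w-v)|\le2\eta r$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
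By Subsection~\ref{sec:smooth}, we may assume that $g$ is smooth and
positive. Lemma~\ref{lem:stamp} and \eqref{eq:w} give $N\le C\eta$, so
it suffices to consider small $\eta$. Write $\ell=\log(1/\eta)\ge1$.
Under \eqref{eq:small}, Lemmas~\ref{lem:energy}--\ref{lem:sup} yield
\begin{equation}\label{eq:closing}
 N\le C_2\bigl(\eta r+\ell\eta^2+\ell N^2/r^2\bigr).
\end{equation}
Fix $\delta\le\min\{\delta_0/2,1/(2C_2)\}$, and then
$K\ge\max\{2/\delta_0,8C_2/\delta\}$. Take $r=K\eta\ell$, which is at
most $r_0$ when $\eta$ is small. If $N\le\delta r^2/\ell$, then
\eqref{eq:small} holds, and \eqref{eq:closing} gives
\begin{equation}\label{eq:improved}
 N\le4C_2K\eta^2\ell\le\tfrac12\,\delta r^2/\ell.
\end{equation}

We apply this to $g_t=f+t(g-f)$ for $0\le t\le1$. Since $v[g_t]=tv$,
the same $\eta$ and $r$ may be used for every $t$. The corresponding
error $N(t)$ is continuous by \eqref{eq:stability}, and $N(0)=0$. By
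\eqref{eq:improved}, it cannot reach $\delta r^2/\ell$. Hence
\eqref{eq:improved} holds at $t=1$, which proves \eqref{eq:det}.
\end{proof}

\section{Fluctuation estimates}\label{sec:fluct}

In this section, we first treat the linear problem. We then estimate
how the linearization error changes when the density is modified.

Take $\Lambda_0=\Lambda\sup f$ and $0<\eps\le1/3$. Write
\[
 \ell=\log(1/\eps),\qquad v_\eps=v[g_\eps],\qquad
 \eta_\eps=\eps+\|Dv_\eps\|_{L^\infty(\Omega)},
\]
and let $\|X\|_{(p)}=(\E|X|^p)^{1/p}$. Note that $\E v_\eps=0$.

\subsection{Estimates for the linear problem}

\begin{lemma}\label{lem:moments}
For every $1\le p<\infty$,
\begin{align}
 \|\eta_\eps\|_{(p)}&\le C_p\,\eps\ell\quad(d=2),&
 \|\eta_\eps\|_{(p)}&\le C_p\,\eps\ell^{1/2}\quad(d\ge3),
 \label{eq:eta}\\
 \bigl\|\|v_\eps\|_{C^{1/4}}\bigr\|_{(p)}&\le C_p\,\eps^{d/2}\quad(d\le3),&
 \bigl\|\|v_\eps\|_{L^\infty}\bigr\|_{(p)}&\le C_p\,\eps^2\ell\quad(d\ge4).
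 \label{eq:v}
\end{align}
If $d\ge3$, then also $\E\int_\Omega|Dv_\eps|^2\le C\eps^2$.
\end{lemma}

\begin{proof}
For $h\in L^1(\Omega)$, extended by zero, set
\[
 [h]^2=\sum_{z\in\Z^d}\Bigl(\int_{\eps(z+Q)}|h|\Bigr)^2
 \le\eps^d\int_\Omega h^2.
\]
The random variables $\int_{\eps(z+Q)}h(g_\eps-f)$ are centered. They
are independent when $z$ runs over a coset of $3\Z^d$. Hoeffding's
inequality on each coset gives
\begin{equation}\label{eq:hoeffding}
 \Bigl\|\int_\Omega h(g_\eps-f)\Bigr\|_{(q)}\le C\sqrt q\,[h],
 \qquad q\ge1.
\end{equation}
By \eqref{eq:green},
\[
 [D_xG(x,\cdot)]^2\le C\eps^2\sum_{|z|\le C/\eps}(1+|z|)^{2-2d}.
\]
This is at most $C\eps^2\ell$ for $d=2$ and $C\eps^2$ for $d\ge3$,
which proves the last assertion. Similarly,
$[G(x,\cdot)]^2\le C\eps^4\ell$ for $d\ge4$.

Choose an $\eps^2$-net of $\Omega$ with at most $C\eps^{-2d}$ points,
and let $q=p+\ell$, so that $(C\eps^{-2d})^{1/q}\le C$. We sum the $q$th
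powers of \eqref{eq:hoeffding} over the net. Since
$\|v_\eps\|_{C^{1,1/2}}\le C$, this proves \eqref{eq:eta} and the second
bound in \eqref{eq:v}.

If $d\le3$, then $L_0^{-1}$ maps $L^2$ boundedly into
$W^{2,2}\subset C^{1/2}$. Thus
$\|G(x,\cdot)-G(x',\cdot)\|_{L^2}\le C|x-x'|^{1/2}$, and
\[
 \|v_\eps(x)-v_\eps(x')\|_{(q)}\le C_q\,\eps^{d/2}|x-x'|^{1/2}.
\]
As $v_\eps=0$ on $\partial\Omega$, Kolmogorov's continuity criterion
gives the first bound in \eqref{eq:v}.
\end{proof}

\begin{lemma}\label{lem:linear-clt}
For $\zeta\in C^\infty(\bar\Omega)$, the variables
$\eps^{-d/2}\int_\Omega v_\eps\zeta$ converge in law to
$\langle\mathcal G,\zeta\rangle$.
\end{lemma}

\begin{proof}
The function $h=fL_0^{-1}\zeta$, extended by zero, is Lipschitz. Let
$Y_z=\int_{z+Q}(\xi-1)$. By the symmetry of $L_0$ and the finite range
of dependence,
\[
 \eps^{-d/2}\int_\Omega v_\eps\zeta
 =\eps^{d/2}\sum_zh(\eps z)Y_z+R_\eps,\qquad
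 \|R_\eps\|_{(2)}\le C_\zeta\,\eps.
\]
The family $(Y_z)$ is stationary, centered and bounded, with finite
range of dependence. Hence the variance of the first term tends to
$\sigma^2\int h^2$. Its cumulant of order $j\ge3$ is
$O(\eps^{jd/2-d})$, which tends to zero. The method of moments
completes the proof.
\end{proof}

\subsection{Homogenization of the linearized equation}

The next estimate is independent of the ellipticity ratio of $L_u$.

\begin{proposition}\label{prop:adjoint}
Let $g$ be smooth with $0<\lambda_0\le g\le\Lambda_0$, and suppose that
$\eta>0$ and $\|Dv[g]\|_{L^\infty}\le\eta$. Put $u=u[g]$. For
$\zeta\in C^\infty(\bar\Omega)$, let $\psi_u$ solve $L_u\psi_u=\zeta$
with zero boundary values, and let $\psi_0=L_0^{-1}\zeta$. Then
\[
 \|\psi_u-\psi_0\|_{L^\infty(\Omega)}\le C\sqrt\eta,
\]
where $C$ also depends on $\lambda_0$ and $\zeta$.
\end{proposition}

\begin{proof}
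There is a fixed $t_0>0$ such that, for $|t|\le t_0$, the function
$V_0=u_0+t\psi_0$ is admissible on $\bar\Omega$ and
\[
 F(D^2V_0)\ge cI,\qquad
 \hat g:=g+S(D^2V_0)-f\ge\lambda_0/2,\qquad
 |\hat g-g-t\zeta|\le Ct^2.
\]
Let $V=u[\hat g]$. Then $S(D^2V)-S(D^2V_0)=g-f=\Div\Phi$. Applying
Lemma~\ref{lem:stamp} twice, we find $|V-V_0|+|u-u_0|\le C\eta$, and
hence
\begin{equation}\label{eq:response}
 |V-u-t\psi_0|\le C\eta.
\end{equation}
By \eqref{eq:concave} and Taylor's formula,
\[
 L_u(V-u-t\psi_u)\ge kg^{1-1/k}(\hat g^{1/k}-g^{1/k})-t\zeta\ge-Ct^2.
\]
Lemma~\ref{lem:abp} gives $V-u-t\psi_u\le Ct^2$. In view of
\eqref{eq:response},
\[
 t(\psi_0-\psi_u)\le C(t^2+\eta).
\]
If $\eta\le t_0^2$, we take $t=\sqrt\eta$ and $t=-\sqrt\eta$. Otherwise,
the assertion follows from $|\psi_u|+|\psi_0|\le C$, which is again a
consequence of Lemma~\ref{lem:abp}.
\end{proof}

For fixed $\zeta\in C^\infty(\bar\Omega)$, define
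\[
 Z(g)=\int_\Omega\bigl(u[g]-u_0-v[g]\bigr)\zeta.
\]

\begin{corollary}\label{cor:sensitivity}
Let $g,g'$ be measurable with values in $[\lambda_0,\Lambda_0]$. If
$|Dv[g]|\le\eta$ and $|Dv[g']|\le\eta$ in $\Omega$, then
\[
 |Z(g')-Z(g)|\le C\sqrt\eta\,\|g'-g\|_{L^1(\Omega)},
\]
where $C$ also depends on $\lambda_0$ and $\zeta$.
\end{corollary}

\begin{proof}
By approximation, we may assume that $g$ and $g'$ are smooth. For
$0\le t\le1$, let $g^t=(1-t)g+tg'$ and $u^t=u[g^t]$. Since $v[\cdot]$ is
affine, $|Dv[g^t]|\le\eta$. By the implicit function theorem, $u^t$ is
continuously differentiable in $t$ with values in
$C^{2,1/2}(\bar\Omega)$. Its derivative vanishes on $\partial\Omega$ and
satisfies $L_{u^t}\partial_tu^t=g'-g$. The operator $L_{u^t}$ is
symmetric by \eqref{eq:divfree}. Therefore
\[
 \frac d{dt}Z(g^t)=\int_\Omega(\psi_{u^t}-\psi_0)(g'-g),
\]
and Proposition~\ref{prop:adjoint} applies.
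\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In this section, we combine the deterministic estimates with the
bounds for $v_\eps$. Theorem~\ref{thm:det}, applied with
$\eta=\eta_\eps\ge\eps$, and \eqref{eq:eta} give
\begin{equation}\label{eq:remainder}
 \bigl\|\|u_\eps-u_0-v_\eps\|_{L^\infty}\bigr\|_{(p)}\le C_p
 \begin{cases}
  \eps^2\ell^3,&d=2,\\
  \eps^2\ell^2,&d\ge3.
 \end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Let $d\le3$. By \eqref{eq:v}, the laws of $\eps^{-d/2}v_\eps$ are tight
in $C(\bar\Omega)$. Lemma~\ref{lem:linear-clt} identifies every limit
as $\mathcal G$. The right-hand side of \eqref{eq:remainder} is
$o(\eps^{d/2})$, so (1) follows.

For (2), take $\lambda_0=\lambda\inf f$. Let $g_\eps^z$ be obtained from
$g_\eps$ by replacing $\omega_z$ with an independent copy. The two
densities have the same law and differ on at most $3^d$ cubes of side
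$\eps$. Moreover, $g_\eps|_\Omega$ depends on at most $C\eps^{-d}$ of the
variables $\omega_z$. The Efron--Stein inequality \cite{Steele},
Corollary~\ref{cor:sensitivity} and \eqref{eq:eta} yield
\[
 \Var Z(g_\eps)\le\frac12\sum_z\E\,|Z(g_\eps^z)-Z(g_\eps)|^2
 \le C\eps^{-d}\eps^{2d}\,\E\eta_\eps\le C\eps^{d+1}\ell.
\]
Since $\E v_\eps=0$, this says that
\[
 \E\Bigl|\eps^{-d/2}\int_\Omega(u_\eps-\E u_\eps-v_\eps)\,\zeta\Bigr|^2
 \le C\eps\ell.
\]
Lemma~\ref{lem:linear-clt} gives the convergence for each $\zeta$. Joint
convergence follows by taking linear combinations of test functions.

For (3), apply Lemma~\ref{lem:quadratic} with $\psi=L_0^{-1}\zeta$. By
\eqref{eq:global-energy} and approximation,
$|Z(g_\eps)|\le C_\zeta\int_\Omega|Dv_\eps|^2$. We take expectations and
use the last assertion of Lemma~\ref{lem:moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The upper bound \eqref{eq:rate} follows from \eqref{eq:v} and
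\eqref{eq:remainder}.

Suppose that $\sigma^2>0$. For $d\le3$, Theorem~\ref{thm:clt}(1) and
Fatou's lemma show that the lower limit in \eqref{eq:lower} is at least
$\E\|\mathcal G\|_{L^1}>0$.

Let $d\ge4$, and let $\psi\in C_c^\infty(\Omega)$. For smooth positive
$g$, we have $\int vL_0\psi=\int(g-f)\psi$. Lemma~\ref{lem:quadratic} and
the first inequality in \eqref{eq:global-energy} therefore give
\begin{equation}\label{eq:reverse}
 \Bigl|\int_\Omega(g-f)\psi\Bigr|
 \le C\|D^2\psi\|_{L^\infty}\|u[g]-u_0\|_{L^1}.
\end{equation}
By approximation, this also holds for $g=g_\eps$. Since $\sigma^2>0$,
the variable $\int_Q(\xi-1)$ is not almost surely zero. We can thus fix
$\chi\in C_c^\infty((0,1)^d)$ such that the bounded, identically
distributed variables
\[
 \alpha_z=\int_Q\bigl(\xi(z+x)-1\bigr)\chi(x)\,dx
\]
satisfy $\E\alpha_z^2>0$. In \eqref{eq:reverse}, take
\[
 \psi(x)=\frac{\eps^2}{f(x)}
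 \sum_{z:\ \eps(z+Q)\subset\Omega}\alpha_z\,\chi(x/\eps-z).
\]
Then $|D^2\psi|\le C_\chi$ and
$\int_\Omega(g_\eps-f)\psi=\eps^{2+d}\sum_z\alpha_z^2$. For small $\eps$,
the sum has at least $c\eps^{-d}$ terms. Taking expectations proves
\eqref{eq:lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan,
\emph{A PDE approach to a 2-dimensional matching problem},
Probab. Theory Related Fields \textbf{173} (2019).

\bibitem{AL} S. Armstrong and J. Lin,
\emph{Optimal quantitative estimates in stochastic homogenization for
elliptic equations in nondivergence form},
Arch. Ration. Mech. Anal. \textbf{225} (2017).

\bibitem{AS} S. Armstrong and C. Smart,
\emph{Quantitative stochastic homogenization of elliptic equations in
nondivergence form}, Arch. Ration. Mech. Anal. \textbf{214} (2014).

\bibitem{dBL} E. del Barrio and J.-M. Loubes,
\emph{Central limit theorems for empirical transportation cost in
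general dimension}, Ann. Probab. \textbf{47} (2019).

\bibitem{BT} E. Bedford and B. A. Taylor,
\emph{The Dirichlet problem for a complex Monge--Amp\`ere equation},
Invent. Math. \textbf{37} (1976).

\bibitem{BlockiABP} Z. B{\l}ocki,
\emph{On uniform estimate in Calabi--Yau theorem},
Sci. China Ser. A \textbf{48} (2005), suppl.

\bibitem{BlockiH} Z. B{\l}ocki,
\emph{Weak solutions to the complex Hessian equation},
Ann. Inst. Fourier \textbf{55} (2005).

\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck,
\emph{The Dirichlet problem for nonlinear second-order elliptic
equations, II}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem{CL} L. Caffarelli and Y. Y. Li,
\emph{A Liouville theorem for solutions of the Monge--Amp\`ere equation
with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
\textbf{21} (2004).

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck,
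\emph{The Dirichlet problem for nonlinear second order elliptic
equations, III}, Acta Math. \textbf{155} (1985).

\bibitem{CS} L. Caffarelli and P. Souganidis,
\emph{Rates of convergence for the homogenization of fully nonlinear
uniformly elliptic pde in random media},
Invent. Math. \textbf{180} (2010).

\bibitem{CSW} L. Caffarelli, P. Souganidis and L. Wang,
\emph{Homogenization of fully nonlinear, uniformly elliptic and
parabolic partial differential equations in stationary ergodic media},
Comm. Pure Appl. Math. \textbf{58} (2005).

\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro,
\emph{Scaling hypothesis for the Euclidean bipartite matching problem},
Phys. Rev. E \textbf{90} (2014).

\bibitem{CLN} S. S. Chern, H. Levine and L. Nirenberg,
\emph{Intrinsic norms on a complex manifold}, in Global Analysis,
Univ. of Tokyo Press, 1969.

\bibitem{Garding} L. G{\aa}rding,
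\emph{An inequality for hyperbolic polynomials},
J. Math. Mech. \textbf{8} (1959).

\bibitem{GT} D. Gilbarg and N. S. Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order},
Springer, 2001.

\bibitem{GH} M. Goldman and M. Huesmann,
\emph{A fluctuation result for the displacement in the optimal matching
problem}, Ann. Probab. \textbf{50} (2022).

\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto,
\emph{Quantitative linearization results for the Monge--Amp\`ere
equation}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem{GW} M. Gr\"uter and K.-O. Widman,
\emph{The Green function for uniformly elliptic equations},
Manuscripta Math. \textbf{37} (1982).

\bibitem{GPS} B. Guo, D. H. Phong and J. Sturm,
\emph{Green's functions and complex Monge--Amp\`ere equations},
J. Differential Geom. \textbf{127} (2024).

\bibitem{Krasovskii} Ju. P. Krasovski\u{\i},
\emph{Isolation of singularities of the Green's function},
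Math. USSR-Izv. \textbf{1} (1967).

\bibitem{LWZ} H. Li, B. Wang and K. Zheng,
\emph{Global $C^{2,\alpha}$ estimate for complex Monge--Amp\`ere
equations on compact K\"ahler manifolds}, arXiv:2610.14870.

\bibitem{Li} S.-Y. Li,
\emph{On the Dirichlet problems for symmetric function equations of the
eigenvalues of the complex Hessian}, Asian J. Math. \textbf{8} (2004).

\bibitem{Reilly} R. C. Reilly,
\emph{On the Hessian of a function and the curvatures of its graph},
Michigan Math. J. \textbf{20} (1973).

\bibitem{Stampacchia} G. Stampacchia,
\emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du
second ordre \`a coefficients discontinus},
Ann. Inst. Fourier \textbf{15} (1965).

\bibitem{Steele} J. M. Steele,
\emph{An Efron--Stein inequality for nonsymmetric statistics},
Ann. Statist. \textbf{14} (1986).

\bibitem{TW} N. S. Trudinger and X.-J. Wang,
\emph{Hessian measures I},
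Topol. Methods Nonlinear Anal. \textbf{10} (1997).

\end{thebibliography}

\end{document}
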